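\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{blank}[theorem]{}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BC}{H^{1,1}_{\mathrm{BC}}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
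\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\N}{\operatorname{N}}

\begin{document}

\title[Complex spaces admitting int-amplified endomorphisms]
{Log Calabi-Yau structure of compact complex spaces admitting int-amplified endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32H50, 14E30, 32J18, 14F18}
\keywords{int-amplified endomorphism, Calabi-Yau type, non-K\"ahler manifold, ramification divisor, multiplier ideal}

\begin{abstract}
We prove that every normal compact complex space $X$ admitting an int-amplified endomorphism is of Calabi-Yau type: there is an effective $\Q$-divisor $\Delta$, supported on the postcritical set, such that $(X,\Delta)$ is lc and $K_X+\Delta\sim_{\Q}0$. The space need not be projective, K\"ahler or $\Q$-Gorenstein, and the projective case contains the conjecture of Broustet and Gongyo. The proof does not use the minimal model program. Its main tool is a convexity theorem which replaces an lc boundary with infinitely many components by a finite one.
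\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We work over $\C$. A compact Riemann surface with a self-map of degree at least two has genus at most one. In higher dimension, one expects an endomorphism which expands in every direction to impose a similar restriction on the canonical class. The basic examples are the {\it polarized} endomorphisms of projective varieties, for which $f^*H\sim qH$ with $H$ ample and $q>1$, and more generally the {\it int-amplified} ones, for which $f^*H-H$ is ample for some ample $H$ (cf.~\cite{Men20}). A normal compact complex space $X$ is of {\it Calabi-Yau type} if it carries an effective $\Q$-divisor $\Delta$ such that $K_X+\Delta\sim_{\Q}0$ and $(X,\Delta)$ is lc. Broustet and Gongyo \cite{BG17} formulated the expected restriction as follows, and proved it for surfaces and for Mori dream spaces.

\begin{conjecture}\label{conj}
A normal projective variety with a polarized endomorphism is of Calabi-Yau type.
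\end{conjecture}

Yoshikawa \cite{Yos21} settled the smooth rationally connected case, Meng \cite[Theorem 1.2]{Men23} the case of smooth threefolds, and Chang and Zhang \cite{CZ25} that of Gorenstein terminal threefolds. Recently Yoshikawa \cite{Yos26} proved the conclusion in all dimensions for int-amplified endomorphisms of projective varieties which are $\Q$-Gorenstein or of klt type. See also \cite{LM26} for the related conjecture of Gongyo on ramification divisors, and \cite{Zho21}, \cite{MZ26} for int-amplified endomorphisms of K\"ahler spaces.

In this paper we remove the assumption that $X$ is projective, or even K\"ahler, together with every assumption on its singularities beyond normality. For this purpose Definition \ref{def-int} extends the term {\it int-amplified} to arbitrary compact complex spaces: it asks that $f^*$ expand $H^1$ and the Bott-Chern group $\BC$ of a resolution. Here is our main result, in which $R_f$ denotes the ramification divisor.

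\begin{theorem}\label{main-thm}
Let $X$ be a normal connected compact complex space. Let $f$ be an int-amplified surjective endomorphism of $X$, or more generally an int-amplified meromorphic self-map which extracts no divisor. Then $X$ is of Calabi-Yau type.

More precisely, let $B$ be an effective $\Q$-divisor with $R_f+B\ge f^*B$, for instance $B=0$. Then there is a $\Q$-divisor $\Delta\ge B$ such that $K_X+\Delta\sim_{\Q}0$, the pair $(X,\Delta)$ is lc, and every component of $\Delta$ has the form $f^k(D)$ with $k\ge1$ and $D$ a component of $R_f$.
\end{theorem}

The following special cases can be stated without the definition.

\begin{corollary}\label{main-cor}
A normal connected compact complex space $X$ of dimension $n$ is of Calabi-Yau type in each of the following cases.
\begin{enumerate}
\item $X$ is a manifold with a surjective endomorphism $f$ such that all eigenvalues of $f^*$ on $H^1(X,\R)$ and on $\BC(X,\R)$ have modulus $>1$.
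\item $X$ has a surjective endomorphism $f$ and a K\"ahler class $\alpha$ such that $f^*\alpha-\alpha$ is K\"ahler. In particular, Conjecture \ref{conj} holds.
\item $X$ is bimeromorphic to a K\"ahler manifold and has a dominant meromorphic self-map which extracts no divisor and whose dynamical degrees satisfy $d_{n-1}<d_n$.
\end{enumerate}
\end{corollary}

Non-K\"ahler examples of (1) are the Hopf manifold $(\C^n\setminus\{0\})/2^{\mathbb Z}$ with the map induced by a finite homogeneous polynomial map of degree $q>1$, and the Iwasawa manifold with $(x,y,z)\mapsto(2x,2y,4z)$.

For projective varieties, our method also reaches endomorphisms with contracting directions.

\begin{theorem}\label{main-thm-psef}
Let $f$ be a surjective endomorphism of an lc projective variety $X$. Suppose that $f^*$ fixes no non-zero pseudo-effective class in $\N^1(X)$. Then $X$ is of Calabi-Yau type if and only if $-K_X$ is pseudo-effective.
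\end{theorem}

Let us outline the proof of Theorem \ref{main-thm}. We start from the series
$$\Theta=\sum_{k\ge1}\frac{(f^k)_*R_f}{(\deg f)^k}.$$
This series, and the averaging identity for log discrepancies which shows that it is lc, are due to Yoshikawa \cite{Yos26} in the projective $\Q$-Gorenstein case. The difficulty is that $\Theta$ usually has infinitely many components. Yoshikawa passes to a finite boundary by extracting eigenvaluations and applying adjunction. We prove instead a convexity theorem which involves no dynamics (Theorem \ref{thm-finite}). It rests on the summation formula for multiplier ideals; the idea of deriving convexity from that formula goes back to Xu and Zhuang \cite{XZ21}.

Two further problems arise when $X$ is not algebraic. First, no multiple of $K_X$ need have a meromorphic section a priori; we construct one in Section \ref{sec-classes}. Second, the convexity theorem needs a projective variety. In Section \ref{sec-descent} we therefore descend log discrepancies to the algebraic reduction of $X$, using the dynamics in place of a canonical bundle formula.

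\section{Preliminaries}

\begin{notation}
Let $X$ be a normal connected compact complex space of dimension $n\ge1$.
\begin{itemize}
\item $\K$ is the field of meromorphic functions on $X$. We put $\K^*_{\Q}=\K^*\otimes\Q$ and $\K^*_{\R}=\K^*\otimes\R$.

\item A {\it model} is a compact complex manifold $W$ with a bimeromorphic morphism to $X$. Any two models are dominated by a third. {\it Exceptional} means exceptional over $X$. By the negativity lemma (cf.~\cite[Lemma 1.3]{Wan21}), the exceptional prime divisors of $W$ are linearly independent in $H^2(W,\R)$.

\item A {\it valuation} is a symbol $v=c\ord_E$, where $c\in\Q_{>0}$ and $E$ is a prime divisor on a model, identified with its strict transforms. A divisor $G$ on a model defines a function $v\mapsto v(G)$ by pullback, and so does an element of $\K^*_{\R}$. We denote these functions by the same letters. All our functions of $v$ are homogeneous of degree one. The restriction $v|_{\K}$ may be trivial. The log discrepancy function of a manifold $W$ is $A_W$.

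\item A {\it form} $\omega$ is a formal $\ell$-th root of a non-zero meromorphic $\ell$-canonical form, possibly multiplied by an element of $\K^*_{\R}$. It has a divisor on $X$ and on each model $W$, and $A_\omega:=A_W+\dv_W\omega$ does not depend on $W$. If $\Delta=-\dv_X\omega$, then $K_X+\Delta\sim_{\R}0$ and $A_\omega$ is the log discrepancy function of $(X,\Delta)$. We call $\omega$ a {\it $\Q$-form} if only rational exponents occur; then $K_X+\Delta\sim_{\Q}0$.

\item A pair whose boundary may have negative coefficients is {\it sub-lc} if all its log discrepancies are non-negative.

\item $\BC(W,\R)$ is the finite dimensional space of closed real $(1,1)$-forms, or currents, modulo $dd^c$-exact ones. On each model we fix a Hermitian form $\gamma$ with $dd^c\gamma^{n-1}=0$ (cf.~\cite{Gau77}). The number $\vol(G)=\int_G\gamma^{n-1}$ then depends only on the class $[G]\in\BC(W,\R)$ of a divisor $G$.

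\item A sequence {\it decays} if it is $O(\rho^k)$ for some $\rho<1$.
\end{itemize}
\end{notation}

\begin{blank}[The averaging operator]\label{set-P}
Let $f:X\dashrightarrow X$ be a dominant meromorphic map of degree $d$. Given models $W,W'$ and $k\ge1$, choose a model $V$ with a bimeromorphic morphism $p_1:V\to W$ over $X$ such that $f^k$ induces a morphism $p_2:V\to W'$.

Take $k=1$ and a prime divisor $E\subset W'$. Let $E_i\subset V$ be the prime divisors mapped onto $E$ by $p_2$, with ramification indices $e_i$ and degrees $r_i$, so that $\sum e_ir_i=d$. We call $v_i=e_i^{-1}\ord_{E_i}$ the {\it preimages} of $w=\ord_E$, and we extend this by homogeneity. They do not depend on the models. By Hironaka's flattening theorem \cite{Hir75}, every valuation is a preimage of some valuation. For a function $\varphi$ on valuations, put
$$(P\varphi)(w)=\sum_i\frac{e_ir_i}{d}\,\varphi(v_i).$$
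Then $P$ preserves inequalities and $P^k$ is the operator attached to $f^k$. For a divisor $G$ on $W$, the number $(P^kG)(\ord_E)$ is the coefficient of $E$ in $d^{-k}p_{2*}p_1^*G$.

For $\phi\in\K$, the {\it characteristic polynomial} $\prod_{y\in f^{-1}(x)}(t-\phi(y))$ has coefficients $c_j\in\K$, and $\phi$ is a root of the monic polynomial with coefficients $c_j\circ f$. If $v_i(\phi)\ge0$ for all preimages $v_i$ of $w$, then $w(c_j)\ge0$ for all $j$. For $\phi\neq0$ the function $P\phi$ is given by the $d$-th root of the norm of $\phi$. Hence $P$ acts on $\K^*_{\Q}$. Finally, for a form $\omega$ and a preimage $v$ of $w$, the Hurwitz formula gives
\begin{equation}\label{eq-hurwitz}
A_{\omega}(w)=A_{f^*\omega}(v).
\end{equation}

We say that $f$ {\it extracts no divisor} if every preimage of $\ord_{D'}$, for a prime divisor $D'\subset X$, has the form $e^{-1}\ord_D$ for a prime divisor $D\subset X$. This is automatic if $f$ is holomorphic, and we assume it from now on. The coefficients of $R_f$ and $f^*B$ along such a $D$ are $e-1$ and $e\ord_{D'}(B)$; we omit the divisors contracted by $f$. The operator $P$ now acts on Weil divisors of $X$, as $d^{-1}f_*$, and $Pf^*B=B$. It sends a prime divisor to a non-negative multiple of a prime divisor. If $\mathbf 1$ is the formal sum of all prime divisors of $X$, then $\mathbf 1-P\mathbf 1=PR_f$. Therefore
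\begin{equation}\label{eq-theta}
\Theta_k:=\sum_{i=1}^kP^iR_f=\mathbf 1-P^k\mathbf 1=d^{-k}(f^k)_*R_{f^k}.
\end{equation}
We write $\Theta$ for the coefficientwise limit of the increasing sequence $\Theta_k$.
\end{blank}

\begin{definition}\label{def-int}
The map $f$ is {\it int-amplified} if there is a model $W$ such that:
\begin{enumerate}
\item[(a)] all eigenvalues of $f^*$ on $H^1(W,\R)$ have modulus $>1$; and
\item[(b)] for every model $W'$, the norms of the linear maps
$$P^k_{W'}:=d^{-k}p_{2*}p_1^*:\BC(W,\R)\to\BC(W',\R)$$
decay.
\end{enumerate}
Here (a) makes sense because all models have the same fundamental group.
\end{definition}

\begin{proposition}\label{prop-cases}
In each case of Corollary \ref{main-cor}, the map $f$ is int-amplified.
\end{proposition}
\begin{proof}
In case (1), take $W=X$. Then $P^k_{W'}$ is $(f^*)^{-k}$ followed by the pullback to $W'$.

In the other two cases, take $W$ K\"ahler. Then (b) implies (a). Indeed, if $\sigma\neq0$ is a holomorphic $1$-form with $f^*\sigma=\lambda\sigma$, then $P^k_W$ multiplies the non-zero class of $i\sigma\wedge\bar\sigma$ by $|\lambda|^{-2k}$.

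In case (2), choose $0<\rho<1$ such that $\rho f^*\alpha-\alpha$ is K\"ahler. Order classes by pseudo-effectivity, and write $\alpha$ also for its pullbacks to models. Then $\alpha\le\rho^k(f^k)^*\alpha$. Since $\alpha$ is big on $W$, every K\"ahler class $\beta$ on $W$ satisfies $\beta\le C\alpha$ for some $C$. So $0\le P^k_{W'}\beta\le C\rho^k\alpha$. The norm of a pseudo-effective class is bounded by a fixed multiple of its mass, and K\"ahler classes span $\BC(W,\R)$. This gives (b).

In case (3), every model is dominated by a K\"ahler model which also dominates $W$, so it suffices to treat such $W'$. Then $P^k_{W'}$ is the pullback to $W'$ followed by $d^{-k}(f^k)_*$. By Poincar\'e duality and the bimeromorphic invariance of dynamical degrees (cf.~\cite{DS04}), the latter operators have exponential growth rate $d_{n-1}/d_n<1$.
\end{proof}

\begin{blank}[The algebraic reduction]\label{set-red}
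Fix a model $W$. There is a smooth projective variety $Z$, of dimension $m\ge0$, with function field $\K$ (cf.~\cite[\S3]{Uen75}). We resolve the map $W\dashrightarrow Z$ without modifying its domain of definition. This gives a model $\mu:W_1\to X$ dominating $W$ and a surjective morphism $\pi:W_1\to Z$ with connected fibres. The indeterminacy locus lies in a divisor of $W$, namely the poles of coordinate functions of $Z$. Hence
\begin{equation}\label{eq-dominate}
\text{every divisor on $W_1$ is at most the pullback of a divisor on $W$.}
\end{equation}
By flattening, $v|_{\K}$ is trivial or a divisorial valuation over $Z$, for every valuation $v$. Conversely, every divisorial valuation $\ord_F$ over $Z$ is such a restriction, since the pullback of $F$ to a suitable model has a component dominating $F$.

Choose a dense Zariski open set $Z^\circ\subseteq Z$ over which $\pi$ is smooth, and which misses the images of the exceptional divisors not dominating $Z$. We call a prime divisor $T\subset Z$ {\it ordinary} if it meets $Z^\circ$. Then $\pi^*T$ has exactly one component meeting $\pi^{-1}(Z^\circ)$. This component has multiplicity one and is the strict transform of a prime divisor $D_T\subset X$, which we also call {\it ordinary}. All other prime divisors of $Z$ or $X$ are {\it special}. By the theorem of Krasnov and Fischer-Forster \cite{Kra75}, \cite{FF79}, only finitely many prime divisors of $W_1$ dominate $Z$. So there are finitely many special divisors. Shrinking $Z^\circ$, we can make any given finite set of prime divisors special. For ordinary $T$ we have
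\begin{equation}\label{eq-pull}
\mu_*\pi^*T=D_T+\sum_{D\text{ special}}\ord_D(\pi^*T)\,D.
\end{equation}

We measure degrees on $Z$ by a very ample divisor. For an effective divisor $T$ and a divisorial valuation $u$ over $Z$, we have (cf.~\cite[Proposition 9.5.13]{Laz04})
\begin{equation}\label{eq-izumi}
u(T)\le A_Z(u)\deg T.
\end{equation}
The volume of a divisor on $X$ means that of its strict transform on $W_1$.
\end{blank}

\begin{lemma}\label{lem-red}
With the notation of \ref{set-red}, the following hold.
\begin{enumerate}
\item There is a constant $C$ with $\deg T\le C\vol(D_T)$ for all ordinary $T$.
\item There is a divisor $G$ on $W_1$ with $A_Z(v|_{\K})\le A_{W_1}(v)+v(G)$ for all $v$. Here the trivial valuation has log discrepancy $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\gamma_Z$ be the Fubini-Study form. The integral of $\pi^*\gamma_Z^{m-1}\wedge\gamma^{n-m}$ over $D_T$ is at most a fixed multiple of $\vol(D_T)$. By Lelong's inequality, the volumes of the fibres over $Z^\circ$ are bounded below by some $c>0$. By Fubini's theorem, the integral is at least $c\deg T$.

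(2) The ideal of $m\times m$ minors of $d\pi$ is cosupported over $Z\setminus Z^\circ$. So it contains $\OO_{W_1}(-G)$ for some effective divisor $G$. Let $v=\ord_E$ with $u=v|_{\K}$ non-trivial, and let $y$ be an equation of $E$ at a general point. There, the pullback of a local generator of $K_Z$ is $y^{A_Z(u)}$ times an $m$-form with at most a logarithmic pole along $E$. Its wedge product with the differentials of $n-m$ local coordinates of $W_1$ therefore has order at least $A_Z(u)-1$ along $E$. This product is a minor of $d\pi$ times a generator of $K_{W_1}$, and every minor occurs in this way. Choosing a minor of least order gives the inequality.
\end{proof}

\begin{lemma}\label{lem-decay}
Let $f$ be int-amplified and let $W$ be as in Definition \ref{def-int}.
\begin{enumerate}
\item $(P^kG)(v)$ decays for every divisor $G$ on $W_1$ and every valuation $v$.
\item $\vol(P^kD)$ decays for every prime divisor $D\subset X$.
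\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq-dominate}, for (1) we may assume that $G$ is an effective divisor on $W$. For any model $W'$, the divisor $d^{-k}p_{2*}p_1^*G$ is effective of class $P^k_{W'}[G]$. So its volume decays, and hence so does each of its coefficients. This proves (1). For (2), take $W'=W_1$ and let $G$ be the strict transform of $D$.
\end{proof}

\section{Boundaries with infinitely many components}\label{sec-finite}

In this section $Z$ is any smooth projective variety of dimension $m$, and $B_Z$ is an $\R$-divisor on $Z$, not necessarily effective. Given non-zero effective $\Q$-divisors $T_i$ and a finitely supported real sequence $b=(b_i)$, we write $T_b=\sum b_iT_i$.

\begin{theorem}\label{thm-finite}
Let $T_1,T_2,\dots$ be non-zero effective $\Q$-divisors on $Z$, and let $c_1,c_2,\dots$ be vectors in a finite dimensional normed real vector space. Let $a_i>0$ satisfy
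$$\sum a_i\deg T_i<\infty\quad\text{and}\quad\sum a_i\|c_i\|<\infty.$$
Suppose that $(Z,B_Z+\sum_{i\le N}a_iT_i)$ is sub-lc for every $N$. Then there is a finitely supported sequence $b_i\ge0$ such that $(Z,B_Z+T_b)$ is sub-lc and $\sum b_ic_i=\sum a_ic_i$.
\end{theorem}

We use two facts about multiplier ideals. The first follows from Nadel vanishing (cf.~\cite[Proposition 9.4.26]{Laz04}): if $H$ is very ample, $D$ is effective and $L_0$ is an integral divisor with $L_0-D$ ample, then $\J(D)\otimes\OO_Z(K_Z+L_0+mH)$ is globally generated. The second is the summation formula of Musta\c{t}\u{a} and Takagi, in the form proved in \cite{JM08}:
\begin{equation}\label{eq-sum}
\J\big(\mathfrak b^{\beta}(\mathfrak a_1+\dots+\mathfrak a_s)^{\lambda}\big)
=\sum_{\lambda_k\ge0,\ \sum\lambda_k=\lambda}\J\big(\mathfrak b^{\beta}\mathfrak a_1^{\lambda_1}\cdots\mathfrak a_s^{\lambda_s}\big).
\end{equation}
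The point of the next proposition is that its bound is independent of the $T_i$ and of their number.

\begin{proposition}\label{prop-vertex}
For every $\delta>0$ there is an integer $C=C(Z,B_Z,\delta)$ with the following property. For any non-zero effective $\Q$-divisors $T_1,\dots,T_N$, each vertex of the polytope
$$\Pi=\{b\in\R^N_{\ge0}\mid \deg T_b\le\delta\text{ and }(Z,B_Z+T_b)\text{ is sub-lc}\}$$
has at most $C$ non-zero coordinates.
\end{proposition}
\begin{proof}
Write $B_Z=B_0-S$ with $B_0$ and $S$ effective and $S$ integral. Effective divisors of bounded degree have bounded numerical classes. So there is a line bundle $L$ such that $\J(D)\otimes L$ is globally generated for every effective $\R$-divisor $D$ with $\deg D\le\deg B_0+\delta+1$. Put $N_0=h^0(Z,L)\ge1$. We show that $C=mN_0+1$ works.

Let $a$ be a vertex. After discarding some of the $T_i$, we may assume that all $a_i>0$. Suppose that $N\ge mN_0+2$. For a divisorial valuation $v$ over $Z$, put
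$$\tau(v)=(v(T_1),\dots,v(T_N))\in\R^N_{\ge0}.$$
Take a log resolution of $B_Z,T_1,\dots,T_N$. Let $E_j$ be the components of the resulting simple normal crossing divisor, and put $\tau_j=\tau(\ord_{E_j})$. Let $\mathcal T$ be the union of all cones spanned by at most $m$ of the $\tau_j$. Since $\tau(v)=\sum v(E_j)\tau_j$, we have $\tau(v)\in\mathcal T$ for every $v$.

Near $a$, the polytope $\Pi$ is cut out by the degree inequality and by one inequality for each $E_j$, with normal vector $\tau_j$. As $a$ is a vertex, there is a set $F$ of $mN_0+1$ indices such that the $\tau_j$ with $j\in F$ are linearly independent and
\begin{equation}\label{eq-active}
\ord_{E_j}(B_0+T_a)=A_Z(\ord_{E_j})+\ord_{E_j}(S)\qquad(j\in F).
\end{equation}

{\bf Step 1.} We select $m+1$ disjoint subsets of $F$. For $j\in F$, let $I_j\subset\OO_Z$ be the ideal of functions $\phi$ with $\ord_{E_j}(\phi)>\ord_{E_j}(S)$, and let $H_j=H^0(Z,I_j\otimes L)$. The intersection of a non-empty family of subspaces of $H^0(Z,L)$ is already the intersection of a non-empty subfamily with at most $N_0$ members. Choose such a subfamily $F_1$ of $F$, then such a subfamily $F_2$ of $F\setminus F_1$, and so on up to $F_m$. At least one index $j_0$ is left; put $F_0=\{j_0\}$. Then
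\begin{equation}\label{eq-helly}
\bigcap_{j\in F_i}H_j\subseteq H_{j_0}\qquad(0\le i\le m).
\end{equation}

{\bf Step 2.} We choose perturbations of $a$. For $t\in\R^{m+1}_{>0}$, consider the Minkowski sum
$$Q_t=\sum_{i=0}^m t_i\cdot\operatorname{conv}\{\tau_j\mid j\in F_i\}.$$
By linear independence, there is a linear map $\R^N\to\R^{m+1}$ sending $\tau_j$ to the $i$-th basis vector for $j\in F_i$. It sends $Q_t$ to $t$, while the image of $\mathcal T$ is a finite union of cones of dimension at most $m$. So we can choose $t$, with $\sum t_i=1$, such that the cone over $Q=Q_t$ meets $\mathcal T$ only at $0$.

For each non-zero $\tau\in\mathcal T$ there is then a vector $u\in\R^N$ such that $\langle u,\tau\rangle<0$ and $\langle u,\cdot\rangle>0$ on $Q$. By compactness, we find $u_1,\dots,u_s$ which are positive on $Q$ and satisfy
\begin{equation}\label{eq-neg}
\min_k\langle u_k,\tau\rangle<0\qquad(0\ne\tau\in\mathcal T).
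\end{equation}
These conditions are open and invariant under positive scaling. So we may assume that each $a+u_k$ has positive rational coordinates and that $\deg T_{a+u_k}\le\delta+1$. Let $\Omega$ be the convex hull of the $u_k$, and choose $\epsilon>0$ such that $\langle u,\cdot\rangle\ge\epsilon$ on $Q$ for all $u\in\Omega$. Choose a $\Q$-divisor $0\le B_1\le B_0$ such that $B_0-B_1$ has the same support as $B_0$, and $\ord_{E_j}(B_0-B_1)\le\epsilon$ for all $j\in F$.

{\bf Step 3.} We claim that $\J(B_1+T_{a+u})\subseteq I_{j_0}$ for every $u\in\Omega$. The minimum of $\langle u,\cdot\rangle$ on $Q$ is $\sum_i t_i\min_{j\in F_i}\langle u,\tau_j\rangle$. So there is an $i$ such that $\langle u,\tau_j\rangle\ge\epsilon$ for all $j\in F_i$. For these $j$ we have
$$\ord_{E_j}(B_1+T_{a+u})\ge\ord_{E_j}(B_0+T_a),$$
and hence $\J(B_1+T_{a+u})\subseteq I_j$ by \eqref{eq-active}. By \eqref{eq-helly}, every global section of $\J(B_1+T_{a+u})\otimes L$ lies in $H_{j_0}$. This sheaf is globally generated, so the claim follows.

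{\bf Step 4.} Choose a positive integer $r$ such that all the $rT_{a+u_k}$ are integral, and put $\mathfrak a=\sum_k\OO_Z(-rT_{a+u_k})$. For every divisorial valuation $v$ we have
\begin{multline*}
A_Z(v)+v(S)-v(B_1)-\tfrac1r v(\mathfrak a)\\
=\big(A_Z(v)-v(B_Z+T_a)\big)+v(B_0-B_1)+\big(-\min_k\langle u_k,\tau(v)\rangle\big).
\end{multline*}
The three terms on the right are non-negative. If the last two vanish, then $v(B_0)=0$, and $\tau(v)=0$ by \eqref{eq-neg}; so the first term is $A_Z(v)+v(S)>0$. Thus the left side is always positive, which means that $\OO_Z(-S)\subseteq\J(B_1;\mathfrak a^{1/r})$. By \eqref{eq-sum} and Step 3,
$$\OO_Z(-S)\subseteq\sum_{u\in\Omega}\J(B_1+T_{a+u})\subseteq I_{j_0}.$$
This contradicts the definition of $I_{j_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-finite}]
We may assume that there are infinitely many $T_i$. Put $\delta=\sum a_i\deg T_i$ and take $C$ from Proposition \ref{prop-vertex}. Let $\mathcal K\subset\prod_i[0,\delta/\deg T_i]$ be the set of sequences $b$ with at most $C$ non-zero entries such that $(Z,B_Z+\sum_{i\le N}b_iT_i)$ is sub-lc for all $N$. It is closed in the product topology, hence compact and metrizable.

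The point $(a_1,\dots,a_N)$ is a convex combination of vertices of the polytope attached to $T_1,\dots,T_N$. So there is a probability measure $\nu_N$ on $\mathcal K$ with $\int b_i\,d\nu_N=a_i$ for $i\le N$. Let $\nu$ be a weak limit of a subsequence of the $\nu_N$. Then $\int b_i\,d\nu=a_i$ for all $i$. By Fubini's theorem, the function $c(b)=\sum b_ic_i$ is $\nu$-integrable, with mean $\sum a_ic_i$.

The mean of an integrable function with values in a finite dimensional space lies in the convex hull of its values. Indeed, otherwise some non-constant affine function is non-negative on the values and zero at the mean. It then vanishes almost everywhere, and we conclude by induction on the dimension. Hence $\sum a_ic_i=c(b)$ for a finite convex combination $b$ of elements of $\mathcal K$. This $b$ is finitely supported, and $(Z,B_Z+T_b)$ is sub-lc.
\end{proof}

\section{Divisor classes and the canonical divisor}\label{sec-classes}

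In this section and the next, $f$ is as in Theorem \ref{main-thm}, the model $W$ is as in Definition \ref{def-int}, and we use the notation of \ref{set-red}. Let $\Cl$ be the space of Weil $\Q$-divisors on $X$ modulo $\dv_X(\K^*_{\Q})$. By \ref{set-P}, the operator $P$ acts on $\Cl$.

\begin{blank}[Flat line bundles]\label{set-flat}
A line bundle on a model has trivial Bott-Chern class if and only if it is unitary flat. Its flat structure is then unique, since pluriharmonic functions on a model are constant. So the kernel of $\Pic(W)\otimes\Q\to\BC(W,\R)$ is
$$\U=H^1(W,U(1))\otimes\Q=H^1(W,\R)/H^1(W,\Q),$$
and it is the same for all models. The characteristic polynomial $\chi\in\mathbb Z[t]$ of $f^*$ on $H^1(W,\R)$ satisfies $\chi(f^*)=0$ on $\U$, and all its roots have modulus $>1$.

Let $\U_0\subseteq\U$ consist of the classes represented by a $\Q$-divisor on one, equivalently on every, model. It is stable under $f^*$. Since $\chi(0)\chi(1)\ne0$, the map $f^*$ is bijective on $\U_0$ and $f^*-1$ is bijective on $\U/\U_0$.
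\end{blank}

Let $\Cl^0$ be the image of $\U_0$ in $\Cl$.

\begin{proposition}\label{prop-cl}
The subspace $\Cl^0$ is $P$-stable and $\Cl/\Cl^0$ is finite dimensional. There is a polynomial $\psi\in\Q[t]$, all of whose roots have modulus $<1$, such that $\psi(P)=0$ on $\Cl$.
\end{proposition}
\begin{proof}
If a $\Q$-divisor $G$ on $W$ has class in $\U_0$, then $p_1^*G\sim_{\Q}p_2^*G'$, where $G'$ represents the image of this class under $(f^*)^{-1}$. So $d^{-1}p_{2*}p_1^*G\sim_{\Q}G'$. Pushing forward to $X$, we see that $P$ preserves $\Cl^0$ and is induced there by $(f^*)^{-1}$. Thus the reciprocal polynomial of $\chi$ annihilates $P|_{\Cl^0}$.

A numerically trivial $\Q$-divisor on $Z$ pulls back to an element of $\U_0$. So $\mu_*\pi^*$ induces a map $\N^1(Z)_{\Q}\to\Cl/\Cl^0$. By \eqref{eq-pull}, its image and the special divisors span $\Cl/\Cl^0$, which is therefore finite dimensional. Fix a norm on $(\Cl/\Cl^0)\otimes\R$. By \eqref{eq-pull} and \eqref{eq-izumi}, the class of $D_T$ has norm $O(\deg T)$. By Lemma \ref{lem-red}(1), the class of any effective divisor $D$ thus has norm $O(\vol D)$. Now Lemma \ref{lem-decay}(2) shows that $P^k\to0$ on $(\Cl/\Cl^0)\otimes\R$. We take for $\psi$ the product of the characteristic polynomial of $P$ on $\Cl/\Cl^0$ and the reciprocal polynomial of $\chi$.
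\end{proof}

\begin{proposition}\label{prop-form}
There is a $\Q$-form on $X$.
\end{proposition}
\begin{proof}
Let $\kappa\in\BC(W,\R)$ be the class of $K_W$. Take $W'=W$ in \ref{set-P}. The ramification formulas for $p_1$ and $p_2$ give
\begin{equation}\label{eq-ram}
p_1^*K_W+R_{p_1}\sim K_V\sim p_2^*K_W+R_{p_2}.
\end{equation}
Hence $\kappa=P^k_W\kappa+d^{-k}[p_{2*}(R_{p_1}-R_{p_2})]$. The divisor $R_{p_1}$ is exceptional and $f^k$ extracts no divisor. So the pushforward of $d^{-k}p_{2*}(R_{p_1}-R_{p_2})$ to $X$ is $-\Theta_k$, by \eqref{eq-theta}.

Let $\overline H$ be the quotient of $\BC(W,\R)$ by the real span of the exceptional divisors. Taking strict transforms gives a linear map $(\Cl/\Cl^0)\otimes\R\to\overline H$. Since $P^k_W\kappa\to0$, the image of $\kappa$ in $\overline H$ is the limit of the images of $-\Theta_k$. By Proposition \ref{prop-cl}, the classes of $\Theta_k$ in $(\Cl/\Cl^0)\otimes\R$ converge to the rational class $(1-P)^{-1}PR_f$. So there is a $\Q$-divisor $G$ on $W$ such that $\kappa-[G]$ is a real combination of exceptional divisors. These are independent in $H^2(W,\R)$, where $\kappa-[G]$ is rational, so the coefficients are rational. After changing $G$, we may thus assume that $U:=K_W-G$ lies in $\U$.

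By \eqref{eq-ram} with $k=1$, the class $(f^*-1)U$ is represented by a $\Q$-divisor. So $U\in\U_0$ by \ref{set-flat}. Hence a multiple of $K_W$ has a non-zero meromorphic section.
\end{proof}

\begin{blank}\label{set-omega}
Fix a $\Q$-form $\omega$. Put $A=A_\omega$ and write $f^*\omega=J\omega$ with $J\in\K^*_{\Q}$. By \eqref{eq-hurwitz},
\begin{equation}\label{eq-A}
A(w)=A(v)+v(J)\quad\text{whenever $v$ is a preimage of $w$.}
\end{equation}
Averaging gives $A=PA+PJ$. Therefore
\begin{equation}\label{eq-hk}
P^kA=A_{h_k\omega},\quad\text{where }h_k=\prod_{i=1}^k(P^iJ)^{-1}\in\K^*_{\Q}.
\end{equation}
Put $\Delta_k=-\dv_X(h_k\omega)$, with $h_0=1$. On prime divisors of $X$, the identity \eqref{eq-hk} reads $P^k(\mathbf 1-\Delta_0)=\mathbf 1-\Delta_k$. By \eqref{eq-theta}, we get
\begin{equation}\label{eq-Dk}
\Delta_k=\Theta_k+P^k\Delta_0.
\end{equation}
In particular $\Delta_k\to\Theta$ coefficientwise, by Lemma \ref{lem-decay}.
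\end{blank}

\section{Descent to the algebraic reduction}\label{sec-descent}

For a $\Q$-form $\eta$ on $Z$, define $A'_\eta(v)=A_\eta(v|_{\K})$, which is $0$ if $v|_{\K}$ is trivial. The aim of this section is the following substitute for the canonical bundle formula.

\begin{theorem}\label{thm-descent}
There is a $\Q$-form $\eta$ on $Z$ such that $A\ge A'_\eta$ and $P^kA'_\eta=A'_{h_k\eta}$ for all $k$.
\end{theorem}

We first consider valuations in the direction of the fibres of $\pi$.

\begin{lemma}\label{lem-hor}
If $v|_{\K}$ is trivial, then $A(v)\ge0$.
\end{lemma}
\begin{proof}
We have $A\ge G:=\dv_{W_1}\omega$ and $v(h_k)=0$. So \eqref{eq-hk} gives $A(v)=(P^kA)(v)\ge(P^kG)(v)$. The right side tends to $0$ by Lemma \ref{lem-decay}.
\end{proof}

Put $A^\flat(v)=0$ if $v|_{\K}$ is trivial. Otherwise, put
$$A^\flat(v)=\inf\{A(v')\mid v'|_{\K}=v|_{\K}\}.$$

\begin{lemma}\label{lem-flat}
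The function $A^\flat$ has the following properties.
\begin{enumerate}
\item Its values are rational numbers, and $A^\flat(\ord_{D_T})=1$ for all but finitely many ordinary $T$.
\item If $v$ is a preimage of $w$, then $A^\flat(w)=A^\flat(v)+v(J)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume $v|_{\K}=\ord_F$ for a prime divisor $F$ on a smooth projective birational model $Z'$ of $Z$. Choose a model $W'$ such that $\pi':W'\to Z'$ is holomorphic, and such that the supports of $\pi'^*F$ and $\dv_{W'}\omega$ together have simple normal crossings over a Zariski open set meeting $F$. Let $t\in\Q$ be the minimum of $A(\ord_E)/\ord_E(\pi'^*F)$ over the components $E$ of $\pi'^*F$ which dominate $F$. After shrinking the open set, every component of $t\pi'^*F-\dv_{W'}\omega$ over it maps onto $F$ or onto $Z'$. Its coefficient is at most $1$, by the choice of $t$ or by Lemma \ref{lem-hor}. So this divisor is sub-lc there. Hence $A(v')\ge t\,v'(\pi'^*F)=t$ whenever $v'|_{\K}=\ord_F$, and equality holds for a multiple of some $\ord_E$. Thus $A^\flat(v)=t$.

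Now fix one model $W'$ over $W_1$ on which $\dv_{W'}\omega$ has simple normal crossing support. Over a dense Zariski open subset of $Z$, the manifold $W'$ and all strata of this support are smooth over $Z$. If $T$ meets that subset, the above computation applies to $W'$ and $F=T$, and it gives $t=1$.

(2) We have $w(\phi)=v(\phi\circ f)$ for $\phi\in\K$, and $\K$ is finite over $f^*\K$. So $u:=v|_{\K}$ is trivial if and only if $w|_{\K}$ is, and we may assume that neither is. Every $v'$ with $v'|_{\K}=u$ is a preimage of some $w'$, and then $w'|_{\K}=w|_{\K}$. In view of \eqref{eq-A}, it remains to show that every $w'$ with $w'|_{\K}=w|_{\K}$ has a preimage restricting to $u$.

Suppose not, and let $v_i$ be the preimages of $w'$. The valuations $u$ and $v_i|_{\K}$ agree on $f^*\K$, so $u$ is not proportional to any $v_i|_{\K}$. By weak approximation, there is a $\phi\in\K$ with $u(\phi)<0$ and $v_i(\phi)\ge0$ for all $i$. The coefficients $c_j$ of its characteristic polynomial satisfy $u(c_j\circ f)=w'(c_j)\ge0$. So $\phi$ is integral over the valuation ring of $u$, a contradiction.
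\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-descent}]
Let $g:Z\dashrightarrow Z$ be the dominant rational map induced by $f^*:\K\to\K$. Take any $\Q$-form $\eta$ on $Z$ and write $g^*\eta=J'\eta$. If $Z$ is a point, take $\eta=1$. By the Hurwitz formula for $g$,
\begin{equation}\label{eq-Aprime}
A'_\eta(w)=A'_\eta(v)+v(J')\quad\text{whenever $v$ is a preimage of $w$.}
\end{equation}
By Lemma \ref{lem-flat}(1), the sum
$$M=\sum_{D\subset X}(A^\flat-A'_\eta)(\ord_D)\,D$$
over the prime divisors of $X$ is a $\Q$-divisor. By Lemma \ref{lem-flat}(2) and \eqref{eq-Aprime}, if $v=e^{-1}\ord_D$ is a preimage of $\ord_{D'}$ with $D,D'\subset X$, then
\begin{equation}\label{eq-M}
\ord_{D'}(M)=v(M)+v(J/J').
\end{equation}
Averaging, we get $M=PM$ in $\Cl$. By Proposition \ref{prop-cl}, the map $1-P$ is injective on $\Cl$. So $M=\dv_Xh$ for some $h\in\K^*_{\Q}$. Replacing $\eta$ by $h\eta$, and $J'$ accordingly, we may assume $M=0$.

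Then \eqref{eq-M} says that $v(J/J')=0$ for all preimages $v$ of all prime divisors of $X$. Let $\phi\in\K^*$ represent a positive power of $J/J'$. The coefficients of its characteristic polynomial have no poles on the normal compact space $X$, so they are constant. Hence $\phi$ is constant, and $v(J)=v(J')$ for every valuation $v$.

Now \eqref{eq-Aprime} gives $P^kA'_\eta=A'_{h_k\eta}$, with the same $h_k$ as in \eqref{eq-hk}. In particular, $A-A'_\eta$ is fixed by $P$. By Lemma \ref{lem-red}(2), there is a $\Q$-divisor $G$ on $W_1$ with $A-A'_\eta\ge G$. So $A-A'_\eta\ge P^kG$ for all $k$, and Lemma \ref{lem-decay} gives $A\ge A'_\eta$.
\end{proof}

\section{Proofs of Theorems \ref{main-thm} and \ref{main-thm-psef}}

\begin{proof}[Proof of Theorem \ref{main-thm}]
We use the notation of \ref{set-omega} and take $\eta$ from Theorem \ref{thm-descent}. Applying $P$ to $f^*B\le R_f+B$ and iterating, we get $B\le\Theta_k+P^kB$. So $B\le\Theta$ by Lemma \ref{lem-decay}. Shrink $Z^\circ$ so that all components of $R_f$, $B$, $\Delta_0$ and $\dv_Z\eta$ are special. Then for $h\in\K^*_{\R}$ and ordinary $T$,
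\begin{equation}\label{eq-same}
\ord_{D_T}(\dv_X(h\omega))=\ord_T(h)=\ord_T(\dv_Z(h\eta)).
\end{equation}
Let $T_1,T_2,\dots$ be the ordinary divisors of $Z$ such that $D_{T_i}$ occurs in $P^kD$ for some $k$ and some special $D\subset X$. This list may be finite or empty. Let $a_i\ge0$ be the coefficient of $D_{T_i}$ in $\Theta$, and let $\ell_i\in\Pic(Z)\otimes\R$ be the class of $T_i$.

{\bf Step 1.} We show that the $\ell_i$ span a finite dimensional space, and that for any norm on it
\begin{equation}\label{eq-l1}
\sum_i a_i\|\ell_i\|<\infty\quad\text{and}\quad
\lim_{k\to\infty}\sum_i|\ord_{D_{T_i}}(\Delta_k)-a_i|\,\|\ell_i\|=0.
\end{equation}

The map
$$\Pic(Z)\otimes\Q\to\Cl\oplus\N^1(Z)_{\Q},\qquad L\mapsto(\mu_*\pi^*L,\ L)$$
is injective. Indeed, if $L\equiv0$ and $\mu_*\pi^*L=\dv_Xh$, then $\pi^*(L-\dv_Zh)$ is exceptional and cohomologically trivial, hence zero.

Let $\Cl'\subseteq\Cl$ be spanned by the classes of the $P^kD$ with $D$ special and $k\ge0$. By Proposition \ref{prop-cl}, it is finite dimensional and the class of each such $P^kD$ decays in $\Cl'\otimes\R$. By \eqref{eq-pull}, each $\ell_i$ maps into $\Cl'\oplus\N^1(Z)_{\Q}$. This proves the first assertion. With \eqref{eq-izumi} and Lemma \ref{lem-red}(1), it also gives a constant $C$ such that
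$$\|\ell_i\|\le C\big(\|D_{T_i}\|_{\Cl'}+\vol(D_{T_i})\big)\quad\text{for all }i.$$
Suppose that $D$ is special and $P^kD=tD_{T_i}$. Then $t\|\ell_i\|$ is at most $C(\|P^kD\|_{\Cl'}+\vol(P^kD))$, which decays in $k$ by the above and Lemma \ref{lem-decay}(2). The components of $R_f$ and $\Delta_0$ are special, so \eqref{eq-l1} follows from \eqref{eq-theta} and \eqref{eq-Dk}.

Note that $\deg T_i=O(\|\ell_i\|)$. By \eqref{eq-izumi}, the statements \eqref{eq-l1} remain true with $\|\ell_i\|$ replaced by $\deg T_i$, or by $v(\pi^*T_i)$ for any fixed valuation $v$.

{\bf Step 2.} We construct a sub-lc boundary on $Z$ with countably many components. Put $\Gamma_k=-\dv_Z(h_k\eta)$. By Lemma \ref{lem-decay}(1), the sequence $v(h_k)$ converges for every valuation $v$. So the special part of $\Gamma_k$ converges to an $\R$-divisor $B_Z$. By \eqref{eq-same} and Step 1, we have
\begin{equation}\label{eq-class}
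K_Z+B_Z+\sum a_i\ell_i=0\quad\text{in }\Pic(Z)\otimes\R,
\end{equation}
and for every valuation $v$,
\begin{equation}\label{eq-limit}
\lim_{k\to\infty}v(\pi^*\Gamma_k)=v(\pi^*B_Z)+\sum a_i\,v(\pi^*T_i).
\end{equation}
Put $G=\pi^*\dv_Z\eta$, so that $A'_\eta\ge G$. By Theorem \ref{thm-descent},
$$A_Z(v|_{\K})-v(\pi^*\Gamma_k)=(P^kA'_\eta)(v)\ge(P^kG)(v),$$
and the right side tends to $0$. Every divisorial valuation over $Z$ is a restriction $v|_{\K}$. So \eqref{eq-limit} shows that $(Z,B_Z+\sum_{i\le N}a_iT_i)$ is sub-lc for all $N$.

{\bf Step 3.} We make this boundary finite and lift it to $X$. Apply Theorem \ref{thm-finite} to the $T_i$ with $a_i>0$ and to the vectors
$$c_i=\big(\ell_i,\ (\ord_D(\pi^*T_i))_{D\subset X\text{ special}}\big).$$
We obtain a sub-lc pair $(Z,\Gamma)$, where $\Gamma=B_Z+\sum b_iT_i$ is a finite sum with $b_i\ge0$ and $\sum b_ic_i=\sum a_ic_i$. By \eqref{eq-class}, we have $\Gamma=-\dv_Z(h\eta)$ for some $h\in\K^*_{\R}$. Put $\Delta=-\dv_X(h\omega)$. By Theorem \ref{thm-descent},
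$$A_{h\omega}=A+h\ge A'_\eta+h=A'_{h\eta}\ge0.$$
So $(X,\Delta)$ is sub-lc. By \eqref{eq-same}, the ordinary part of $\Delta$ is $\sum b_iD_{T_i}$. For a special $D\subset X$, the choice of $c_i$ and \eqref{eq-limit} give
$$\ord_D(h)=\ord_D\pi^*(\Gamma_0-\Gamma)=\lim_{k\to\infty}\ord_D\pi^*(\Gamma_0-\Gamma_k)=\lim_{k\to\infty}\ord_D(h_k).$$
So $\Delta$ and $\Theta=\lim\Delta_k$ have the same coefficient along $D$. Therefore $\Delta\ge B\ge0$, and every component of $\Delta$ occurs in $\Theta$.

{\bf End of the proof.} Write $h=\prod\phi_j^{t_j}$ with finitely many $\phi_j\in\K^*$ and $t_j\in\R$. Consider the three conditions that $A_{h\omega}\ge0$, that $\Delta\ge B$, and that every component of $\Delta$ occurs in $\Theta$. The first can be checked on one log resolution of the divisors of $\omega$ and the $\phi_j$. So together they form a finite system of linear equations and inequalities in the $t_j$ with rational coefficients. It has a real solution, hence a rational one. For this solution $\Delta$ is a $\Q$-divisor and $K_X+\Delta\sim_{\Q}0$.
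\end{proof}

Corollary \ref{main-cor} now follows from Proposition \ref{prop-cases}.

\begin{proof}[Proof of Theorem \ref{main-thm-psef}]
Only the ``if'' part needs a proof. Here $f$ is finite and $R_f\sim K_X-f^*K_X$ is $\Q$-Cartier. Taking norms of local equations shows that $P=d^{-1}f_*$ preserves $\Q$-Cartier divisors, compatibly with its action on functions of valuations. It acts on $\N^1(X)$ as $(f^*)^{-1}$. Let $A_X\ge0$ be the log discrepancy function of $X$. If $v$ is a preimage of $w$, then $A_X(w)=A_X(v)+v(R_f)$. As in \cite{Yos26}, we obtain
$$A_X-\Theta_k=P^kA_X\ge0\quad\text{and}\quad K_X+\Theta_k\equiv P^kK_X.$$
So $(X,\Theta_k)$ is lc and $-(K_X+\Theta_k)$ is pseudo-effective. In particular, the degrees of the $\Theta_k$ are bounded, and $\sum_{i\ge1} P^iR_f$ converges absolutely in $\N^1(X)$. The limit of $-P^kK_X$ is then a pseudo-effective class fixed by $f^*$, so it is zero.

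Take a resolution $\mu:Z\to X$ and write $K_Z+B_Z=\mu^*K_X$. If $R_f=0$, put $\Delta=0$. Otherwise, apply Theorem \ref{thm-finite} with $T_i=\mu^*P^iR_f$, $a_i=1$ and $c_i$ the class of $P^iR_f$ in $\N^1(X)$, and put $\Delta=\sum b_iP^iR_f$. In both cases $(X,\Delta)$ is lc and $K_X+\Delta\equiv0$. As above, we may take the $b_i$ rational. A numerically trivial lc divisor on a projective variety is $\Q$-linearly trivial by \cite[Theorem 1.2]{Gon13}, so $K_X+\Delta\sim_{\Q}0$.
\end{proof}

\begin{remark}
Suppose in Theorem \ref{main-thm} that $X$ has no non-constant meromorphic function. Then $X$ has finitely many prime divisors, and their sum $D$ satisfies $R_f+D\ge f^*D$. So $(X,D)$ itself is lc and $K_X+D\sim_{\Q}0$. If $X$ has no divisor at all, then $K_X$ is torsion.
\end{remark}

Our method produces a boundary but does not describe $X$, and it gives no bound on the index of $K_X+\Delta$. In Theorem \ref{main-thm-psef}, we were also unable to decide whether $-K_X$ is automatically pseudo-effective. This leaves the following open.

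\begin{question}
\leavevmode
\begin{enumerate}
\item In Theorem \ref{main-thm}, for $X$ not necessarily K\"ahler, is there an lc pair $(X,\Delta)$ with $N(K_X+\Delta)\sim0$, where $N$ depends only on $\dim X$?
\item If $1$ is not an eigenvalue of $f^*|_{\N^1(X)}$ for a surjective endomorphism $f$ of an lc projective variety $X$, must $-K_X$ be pseudo-effective?
\end{enumerate}
\end{question}

\begin{thebibliography}{Wan21}

\bibitem[BG17]{BG17}
A.~Broustet and Y.~Gongyo, Remarks on log Calabi-Yau structure of varieties admitting polarized endomorphisms, Taiwanese J. Math. \textbf{21} (2017), no. 3, 569--582.

\bibitem[CZ25]{CZ25}
W.~Chang and D.-Q.~Zhang, Log Calabi-Yau structure of algebraic varieties admitting a polarized endomorphism, arXiv:2509.17927.

\bibitem[DS04]{DS04}
T.-C.~Dinh and N.~Sibony, Regularization of currents and entropy, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{37} (2004), 959--971.

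\bibitem[FF79]{FF79}
G.~Fischer and O.~Forster, Ein Endlichkeitssatz f\"ur Hyperfl\"achen auf kompakten komplexen R\"aumen, J. Reine Angew. Math. \textbf{306} (1979), 88--93.

\bibitem[Gau77]{Gau77}
P.~Gauduchon, Le th\'eor\`eme de l'excentricit\'e nulle, C. R. Acad. Sci. Paris S\'er. A \textbf{285} (1977), 387--390.

\bibitem[Gon13]{Gon13}
Y.~Gongyo, Abundance theorem for numerically trivial log canonical divisors of semi-log canonical pairs, J. Algebraic Geom. \textbf{22} (2013), no. 3, 549--564.

\bibitem[Hir75]{Hir75}
H.~Hironaka, Flattening theorem in complex-analytic geometry, Amer. J. Math. \textbf{97} (1975), 503--547.

\bibitem[JM08]{JM08}
S.-Y.~Jow and E.~Miller, Multiplier ideals of sums via cellular resolutions, Math. Res. Lett. \textbf{15} (2008), no. 2, 359--373.

\bibitem[Kra75]{Kra75}
V.~A.~Krasnov, Compact complex manifolds without meromorphic functions, Mat. Zametki \textbf{17} (1975), 119--122.

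\bibitem[Laz04]{Laz04}
R.~Lazarsfeld, Positivity in algebraic geometry II, Springer-Verlag, Berlin, 2004.

\bibitem[LM26]{LM26}
Y.~Luo and S.~Meng, Log Calabi-Yau structure for endomorphisms on $\mathbf P^n$, arXiv:2608.02114.

\bibitem[MZ26]{MZ26}
S.~Matsumura and G.~Zhong, Positivity of compact K\"ahler varieties admitting an int-amplified endomorphism, arXiv:2609.09869.

\bibitem[Men20]{Men20}
S.~Meng, Building blocks of amplified endomorphisms of normal projective varieties, Math. Z. \textbf{294} (2020), 1727--1747.

\bibitem[Men23]{Men23}
S.~Meng, Log Calabi-Yau structure of projective threefolds admitting polarized endomorphisms, Int. Math. Res. Not. IMRN (2023), arXiv:2204.11244.

\bibitem[Uen75]{Uen75}
K.~Ueno, Classification theory of algebraic varieties and compact complex spaces, Lecture Notes in Mathematics, Vol. \textbf{439}, Springer-Verlag, Berlin, 1975.

\bibitem[Wan21]{Wan21}
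J.~Wang, On the Iitaka conjecture $C_{n,m}$ for K\"ahler fibre spaces, Ann. Fac. Sci. Toulouse Math. (6) \textbf{30} (2021), 813--897.

\bibitem[XZ21]{XZ21}
C.~Xu and Z.~Zhuang, Uniqueness of the minimizer of the normalized volume function, Camb. J. Math. \textbf{9} (2021), 149--176.

\bibitem[Yos21]{Yos21}
S.~Yoshikawa, Structure of Fano fibrations of varieties admitting an int-amplified endomorphism, Adv. Math. \textbf{391} (2021), Paper No. 107964.

\bibitem[Yos26]{Yos26}
S.~Yoshikawa, Construction of log Calabi-Yau boundaries from int-amplified endomorphisms, arXiv:2610.09437.

\bibitem[Zho21]{Zho21}
G.~Zhong, Int-amplified endomorphisms of compact K\"ahler spaces, Asian J. Math. \textbf{25} (2021), 369--392.

\end{thebibliography}
\end{document}
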